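\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[top=25mm,bottom=25mm,left=28mm,right=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{df}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}

\title{Counting short monochromatic odd cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the $k$-colour Ramsey multiplicity constant of the cycle $C_n$ for every $k$ and every odd $n\ge Ck^{35}$. In any $k$-edge-colouring of a large complete graph, at least a $2^{-(k-1)(n-1)}-o(1)$ proportion of the $n$-cycles are monochromatic, and this is best possible. The result is an exact counting version of a problem of Erd\H os and Graham, who asked how short a monochromatic odd cycle must appear in a $k$-edge-colouring of $K_{2^k+1}$. One step of the proof is a bound for their problem that is polynomial in $k$. The proof combines spectral methods with a rank argument using anticommuting matrices.
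\end{abstract}

\section{Introduction}

Ramsey theory asks when a monochromatic copy of a graph is unavoidable, and how many copies are unavoidable after that point. Exact answers are scarce, particularly for non-bipartite graphs and a growing number of colours.

For odd cycles there is a natural candidate for the best colouring. Split the vertices into $2^{k-1}$ equal sets, use $k-1$ bipartite graphs to cover the edges between the sets, and use the last colour inside the sets. We call this the \emph{doubling colouring}. Jenssen and Skokan \cite{JS} proved that it determines the Ramsey number $R_k(C_n)$ when $k$ is fixed and $n$ is a sufficiently large odd number. To improve on it, one could try to use more than $2^{k-1}$ sets while keeping all short odd cycles out of the first $k-1$ colours. Whether this is possible is a question of Erd\H os and Graham.

\begin{problem}[Erd\H os and Graham \cite{EG}]
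Estimate the least integer $L(k)$ such that some colour contains an odd cycle of length at most $L(k)$ whenever the edges of $K_{2^k+1}$ are coloured with $k$ colours.
\end{problem}

Day and Johnson \cite{DJ} showed that $L(k)\ge 2^{\Omega(\sqrt{\log k})}$, and Gir\~ao and Hunter \cite{GH} showed that $L(k)\le 2^k/k^{1-o(1)}$. The best published upper bound comes from the Lov\'asz theta function.

\begin{theorem}[Janzer and Yip \cite{JY}]
$L(k)=O(k^{3/2}2^{k/2})$.
\end{theorem}

Luo and Xu \cite{LX} extended this to higher chromatic numbers. Axenovich, Cames van Batenburg, Janzer, Michel and Rundstr\"om \cite{ACJMR} found much shorter cycles when the number of vertices exceeds $2^k$ by a substantial factor.

We study the counting version of the problem. The \emph{Ramsey multiplicity constant} $c_k(F)$ is the limit, as $N\to\infty$, of the least proportion of copies of $F$ that are monochromatic in a $k$-edge-colouring of $K_N$. Goodman \cite{Go} and Sidorenko \cite{Si} proved that $c_2(C_n)=2^{1-n}$ for all odd $n$, so a random colouring is optimal for two colours. For more colours and odd $n$, the doubling colouring does better than a random one, and gives $c_k(C_n)\le 2^{-(k-1)(n-1)}$. The only values with $k\ge3$ and $n$ odd that we know of are $c_3(C_3)=1/25$ \cite{CKPSTY} and $c_4(C_3)=1/256$ \cite{KPS}, both found using flag algebras. For other graphs, see \cite{FW,KNNVW}.

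Our main result is that the doubling colouring is optimal for every number of colours, already for cycles whose length is polynomial in that number.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $k\ge1$ and every odd $n\ge Ck^{35}$,
\[
c_k(C_n)=2^{-(k-1)(n-1)}.
\]
\end{theorem}

Some growth of $n$ with $k$ is necessary. If $n<L(k-1)$, then we can use $2^{k-1}+1$ sets in place of $2^{k-1}$, and the formula fails.

We prove a more precise statement, with no error term and with information about equality. A \emph{weighted $k$-colouring} consists of a finite set $V$, a probability measure $\mu$ giving every vertex positive weight, and a colouring with $k$ colours of all edges and loops on $V$. Let $W_a(x,y)$ be $1$ if $xy$ has colour $a$ and $0$ otherwise. We view $W_a$ as an operator on $L^2(\mu)$. Thus $\tr W_a^n$ is the probability that $n$ independent random vertices form a closed walk of colour $a$.

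\begin{theorem}\label{thm:weighted}
Let $n\ge Ck^{35}$ be odd and let $\tau=2^{1-k}$. Every weighted $k$-colouring satisfies
\[
\sum_{a=1}^k\tr W_a^n\ge\tau^{n-1}.
\]
If equality holds, then $V$ can be partitioned into sets of measure $\tau$ spanning one colour and sets of measure $2\tau$ spanning at most two colours, so that each monochromatic closed walk of length $n$ stays inside one set.
\end{theorem}

Theorem \ref{thm:main} follows by giving $K_N$ the uniform measure and arbitrary loops, as only $O_n(N^{n-1})$ closed walks of length $n$ repeat a vertex. Sets of the second kind do occur. In a doubling colouring with $2^{k-2}$ sets and $k-1$ colours, we may split the last colour into two so that every vertex has the same degree in both.

Theorem \ref{thm:weighted} implies that $L(k)$ is at most polynomial in $k$, so we have to prove this on the way. We have not optimised the exponent.

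\begin{theorem}\label{thm:L}
$L(k)=O(k^{11/2})$.
\end{theorem}

\subsection{Proof overview}

To prove Theorem \ref{thm:L} we take a tensor product over the colours, as in \cite{Lo,JY}, but finish with a dimension count in the spirit of Haemers \cite{Ha}. Anticommuting matrices, used as in Tsirelson's construction \cite{Ts}, give each vertex a subspace of exactly half the dimension in each colour. Adjacent vertices receive nearly orthogonal subspaces. We show that the tensor products of these subspaces are linearly independent, so there are at most $2^k$ vertices.

Now suppose that there are few monochromatic closed walks of length $n$. At each vertex, each colour is either \emph{heavy}, meaning that its walks grow faster than $\tau^j$, or \emph{light}. Heavy colours have almost no short odd cycles, and light colours have norm at most about $\tau$. We split each heavy colour along local bipartitions and each light colour at random. This divides the vertices into $2^k$ cells. A vertex with $t$ light colours expects to lie in a cell of measure at most about $t2^{-t}\tau\le\tau/2$. Near-equality produces \emph{classes}, which are sets of measure about $t\tau$ with $t\in\{1,2\}$, spanning essentially $t$ colours. A similar optimisation over subcubes appears in \cite{LSS,JS}.

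This argument makes a relative error of $1/\mathrm{poly}(k)$, far more than the measure of one class. To reach an exact result we keep the classes already found, and repeat the argument only on the vertices that they do not account for. Theorem \ref{thm:L} guarantees that the old classes and the new cells together occupy at most $2^k$ places, with no error. The remaining measure halves in each round. Finally, each class has measure at most $t\tau$, by a robust form of Sidorenko's inequality.

\section{Proof}

\subsection{Colourings without short odd cycles}

We use the standard ball-growing argument \cite{LS}, versions of which were applied to this problem in \cite{GH,ACJMR}.

\begin{lemma}\label{lem:balls}
Give positive weights to at most $M$ vertices of a graph, and let $r\ge1$ and $0<\beta\le1$. There are sets of weighted vertices, called clusters, at pairwise distance greater than $r$, with the following properties. Each cluster lies within distance $r\beta^{-1}\log_2M$ of one of its vertices, its centre. The weight outside the clusters is at most $\beta$ times the weight inside them.
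\end{lemma}

\begin{proof}
Take a heaviest remaining vertex, and let $b_i$ be the remaining weight within distance $ir$ of it. Let $i\ge0$ be least with $b_{i+1}\le(1+\beta)b_i$. Then $2^{\beta i}\le(1+\beta)^i\le M$. Make the remaining weighted vertices within distance $ir$ into a cluster, discard the others within distance $(i+1)r$, and repeat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L}]
Let $p=k+2$, $r=\lceil5p^{9/2}\rceil$ and $\rho=2\sqrt p/r$. Suppose that a $k$-edge-colouring of $K_{2^k+1}$ has no monochromatic odd cycle of length at most $4rp+1$. For now, fix one colour class $G$.

Apply Lemma \ref{lem:balls} $p$ times, with $\beta=1$ and separation $2r$, each time giving weight one to the vertices not yet in a cluster. Every vertex ends up in a cluster. If $x$ is within distance $r$ of a cluster $K$ of round $i$, with centre $c$, put
\[
f_i(x)=(-1)^{d(c,x)}\bigl(1-d(x,K)/r\bigr).
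\]
Otherwise put $f_i(x)=0$. The ball of radius $2rp$ around $c$ is bipartite, so $|f_i(x)+f_i(y)|\le1/r$ for each edge $xy$ of $G$. Every $x$ has $f_i(x)=\pm1$ for some $i$, and the index and sign give a proper $2p$-colouring of $G$. Moreover, the unit vectors $v_x=f(x)/\|f(x)\|\in\mathbb R^p$ satisfy $\|v_x+v_y\|\le\rho$ on edges.

Choose Hermitian matrices $\Gamma_1,\dots,\Gamma_p$ with $\Gamma_i^2=I$ and $\Gamma_i\Gamma_j=-\Gamma_j\Gamma_i$ for $i\ne j$. They have trace zero, so $P_x=\frac12(I+\sum_iv_{x,i}\Gamma_i)$ is an orthogonal projection onto a subspace of half the dimension. Since $P_x$ and $P_y$ project onto $+1$-eigenspaces,
\[
2P_xP_y=\sum_i(v_{x,i}+v_{y,i})P_x\Gamma_iP_y .
\]
For $|t|\le\rho$, the Fourier series of the triangular wave gives
\[
t=\frac{8\rho}{\pi^2}\sum_{j\ge0}\frac{(-1)^j}{(2j+1)^2}\sin\frac{(2j+1)\pi t}{2\rho},
\]
and the absolute values of the coefficients sum to $\rho$. By the addition formula for the sine, there are maps $\phi,\psi:\mathbb R\to\ell_2$ with $\|\phi(t)\|^2=\|\psi(t)\|^2=\rho$ such that $\langle\phi(t),\psi(t')\rangle=t+t'$ whenever $|t+t'|\le\rho$. Define
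\[
A_x=\bigoplus_i\phi(v_{x,i})\otimes P_x,\qquad B_x=\bigoplus_i\psi(v_{x,i})\otimes\Gamma_iP_x,
\]
where a direct sum of maps with a common domain means that they are stacked. These maps have norm at most $\sqrt{p\rho}$, and $A_x^*B_y=B_x^*A_y=2P_xP_y$ on edges. The proper $2p$-colouring and a regular simplex give vectors $u_x$ with $\|u_x\|^2=2p-1$ and $\langle u_x,u_y\rangle=-1$ on edges. Put
\[
R_x=8^{-1/2}\bigl((u_x\otimes(A_x+B_x))\oplus(A_x-B_x)\bigr),\qquad T_x=P_x\oplus R_x.
\]
Then $R_x=R_xP_x$ and $\|R_x\|^2\le p^2\rho$. On edges we have $R_x^*R_y=-P_xP_y$, and so $T_x^*T_y=0$.

Carry this out for every colour $a$, and record the colour as a superscript. The range of $\bigotimes_aP_x^a$ has a $2^{-k}$ fraction of the full dimension. There are $2^k+1$ vertices, so we can choose $\xi_x$ in these ranges, not all zero, with $\sum_x\xi_x=0$. The vectors $\eta_x=(\bigotimes_aT_x^a)\xi_x$ are pairwise orthogonal and not all zero. Let $\eta$ be their sum, and let $\Pi_a$ project the $a$th tensor factor onto its first summand. The $\Pi_a$ commute and $\Pi_1\cdots\Pi_k\eta=\sum_x\xi_x=0$. Hence $\|\eta\|^2\le\sum_a\|(I-\Pi_a)\eta\|^2$.

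For $x\neq y$, the vectors $(I-\Pi_a)\eta_x$ and $(I-\Pi_a)\eta_y$ are orthogonal unless $xy$ has colour $a$. Grouping them by the proper $2p$-colouring of that colour class gives
\[
\|(I-\Pi_a)\eta\|^2\le2p\sum_x\|(I-\Pi_a)\eta_x\|^2\le2p^3\rho\sum_x\|\eta_x\|^2=2p^3\rho\|\eta\|^2.
\]
This is a contradiction, because $2kp^3\rho<1$.
\end{proof}

We will apply Theorem \ref{thm:L} through the following lemma.

\begin{lemma}\label{lem:pack}
Let $G_1,\dots,G_k$ be graphs, let $r\ge1$, and let $U$ be a finite set. In each colour $a$, an element of $U$ may have a position in $V(G_a)$, a sign in $\{\pm1\}$, both or neither. Suppose the following.
\begin{enumerate}[label=(\roman*)]
\item No odd closed walk in $G_a$ of length at most $rL(k)$ passes through a position.
\item If two elements have signs and positions in colour $a$, and a walk of length $j\le rL(k)$ joins the positions, then the product of the signs is $(-1)^j$.
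\item For any two distinct elements there is a colour in which they have opposite signs, or have positions joined by an odd walk of length at most $r$.
\end{enumerate}
Then $|U|\le2^k$.
\end{lemma}

\begin{proof}
Colour each pair using (iii). If $|U|>2^k$, there is an odd cycle of length at most $L(k)$ in some colour. By (i), one of its elements has a sign in that colour. Cut the cycle at its signed elements. Each piece is a single edge with opposite signs at its ends, or consists of edges that come from walks. In either case, by (ii), the sign changes along the piece exactly when the piece has odd length. So the cycle is even, a contradiction.
\end{proof}

\subsection{One or two colours}

Let $U$ be a symmetric $[0,1]$-valued kernel on a finite probability space, and let $n\geq3$ be odd. The inequality of Goodman and Sidorenko \cite{Go,Si} states that
\begin{equation}\label{eq:sid}
\tr U^n+\tr(1-U)^n\ge2^{1-n}.
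\end{equation}
To see it, note that $1-U$ is obtained from $-U$ by adding a projection of rank one. Their eigenvalues interlace, so the left side is $\int nx^{n-1}\,dx$ over a set of total length one. The integral is least for $[-1/2,1/2]$. We need a version that allows some uncoloured pairs.

\begin{lemma}\label{lem:robust}
Let $n$ be a sufficiently large odd number and let $t\in\{1,2\}$. On a finite measure space of total measure $m$, let $U_1,\dots,U_t,E$ be non-negative symmetric kernels with sum $1$. Suppose that $\|U_a\|\le1.01m/t$ for each $a$ and that $e=\iint E\le10^{-4}m^2$. Then
\[
\sum_a\tr U_a^n\ge t(m/t)^n\exp(-20ne/m^2).
\]
\end{lemma}

\begin{proof}
Scale so that $m=1$. If $t=2$, then \eqref{eq:sid} for triangles lets us assume that $\tr U_1^3\ge1/8-2e\ge0.12$. For $0\le x\le1$, let $U=U_1+xE$, and let $\nu$ be its largest eigenvalue, which is also its norm. We claim that $\nu\ge0.49$ and $\tr U^n\ge\nu^n/2$.

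The squares of all eigenvalues sum to at most $\iint U\le\nu$, so the squares of those other than $\nu$ sum to at most $\nu-\nu^2$. If $t=1$, then $\nu\ge1-e$ and the claim follows. If $t=2$, then
\[
0.49\le1-e-\|U_2\|\le\nu\le0.505+\sqrt e\le0.515 .
\]
An eigenvalue at most $-0.45$ would give $\tr U^3\le0.515^3-0.45^3+(1/4-0.45^2)^{3/2}<0.12$, which is false. So the negative eigenvalues contribute at least $-0.45^{n-2}/4$ to $\tr U^n$, and the claim follows again.

The kernel of $U^{n-1}$ is bounded pointwise by $\nu^{n-3}$. Therefore
\[
\frac{d}{dx}\tr U^n\le ne\nu^{n-3}\le20ne\tr U^n ,
\]
and $\tr U_1^n\ge\exp(-20ne)\tr(U_1+E)^n$. If $t=1$, then $U_1+E=1$. If $t=2$, apply \eqref{eq:sid} to $U_1+E$.
\end{proof}

\subsection{Reduced graphs}

We now begin the proof of Theorem \ref{thm:weighted}. Let $\gamma>0$ be a small absolute constant, and let $C$ be large in terms of $\gamma$. Constants implicit in $O(\cdot)$ are absolute and do not depend on $\gamma$. Put $\lambda=\lfloor n^{1/35}\rfloor$, so that $\lambda\ge k$ is large and $L(k)\le\lambda^7$. Set
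\begin{gather*}
s=(n-1)/2,\qquad \sigma=\tau/2=2^{-k},\qquad \eps=\lambda^{-6},\qquad \alpha=2^{-10\lambda},\qquad \delta=\alpha^6,\\
D=\lambda^{18},\qquad g=\lambda^{26},\qquad H=\lambda^{28}.
\end{gather*}
Write $W_a^j(x,y)$ for the kernel of $W_a^j$, and $\deg_a(x,A)$ for the measure of the set of colour-$a$ neighbours of $x$ in $A$. We measure sets of edges as sets of ordered pairs, using $\mu\times\mu$.

Let $T=\sum_a\tr W_a^n$. We may assume that $\mu$ minimises $T$ for the given colouring, after deleting vertices of weight zero, and that $T\le\tau^{n-1}$. It suffices to show that then $T=\tau^{n-1}$ and the partition in the theorem exists. As in \cite{MS}, minimality forces all partial derivatives of $T$ with respect to the weights to be equal. Thus
\begin{equation}\label{eq:opt}
\sum_aW_a^n(x,x)=T\le\tau^{n-1}\qquad\text{for every }x\in V.
\end{equation}
By splitting vertices into identical twins, which preserves \eqref{eq:opt}, we may assume that all weights are at most $\alpha$.

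The function $W_a^j\one$ is pointwise non-increasing in $j$. Define the \emph{level} $h_a(x)$ to be the largest integer $\theta\in[1,H]$ with $W_a^s\one(x)\ge2^\theta\tau^s$, and to be $0$ if there is none. Since $W_a^s\one\ge W_a(W_a^s\one)$, we have
\begin{equation}\label{eq:lip}
h_a(x)\ge\theta-60\lambda\quad\text{if }\deg_a(x,A)\ge\delta\text{ and }h_a\ge\theta\text{ on }A.
\end{equation}

\begin{lemma}\label{lem:norm}
If $f$ is supported on $B=\{x:h_a(x)<H\}$, then $\|W_af\|_2\le(1+\eps)\tau\|f\|_2$.
\end{lemma}

\begin{proof}
Let $\nu^2$ be the largest eigenvalue of the restriction of $W_a^2$ to $B$. Choose a non-negative eigenfunction with maximum $1$, attained at $x\in B$. Let $j\in\{s,s+1\}$ be even. Then $\nu^j\le W_a^j\one(x)\le2^H\tau^s$, so $\nu\le2^{(H+k)/s}\tau\le(1+\eps)\tau$.
\end{proof}

The next lemma is proved by dependent random choice \cite{FS}.

\begin{lemma}\label{lem:parts}
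For each colour $a$ there are at most $\alpha^{-2}$ disjoint sets, called parts, with the following properties. Each part $P$ has measure at least $3\delta$, and $h_a$ is constant on it. If $A,B\subseteq P$ have measure at least $\delta$, then $\langle\one_A,W_a^2\one_B\rangle\ge\delta^5$. The colour-$a$ edges with an end outside the parts have measure at most $2\alpha+6\alpha^4$.
\end{lemma}

\begin{proof}
Call a pair $(x,y)$ poor if $W_a^2(x,y)<\eta:=\alpha\delta^2/8$. Let $R$ be the set of vertices not yet used, and suppose that $\int_R\deg_a(x,V)\,d\mu(x)>\alpha$. Let $N$ be the colour-$a$ neighbourhood of a random vertex. With probability at least $\alpha/2$ we have $\mu(N\cap R)\ge\alpha/2$. The poor pairs in $N$ have expected measure at most $\eta$, so their measure exceeds $\delta^2/2$ with probability at most $\alpha/4$. Choose an outcome with $\mu(N\cap R)\ge\alpha/2$ in which this does not happen, remove $N\cap R$ from $R$, and repeat.

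We obtain at most $2/\alpha$ sets. Subsets $A,B$ of one of them, of measure at least $\delta$, satisfy $\langle\one_A,W_a^2\one_B\rangle\ge\eta\delta^2/2\ge\delta^5$. Finally, split the sets according to level, and discard the pieces of measure less than $3\delta$.
\end{proof}

The \emph{reduced graph} $G_a$ has the parts as vertices. Two parts $P,P'$, possibly equal, are adjacent if the colour-$a$ pairs in $P\times P'$ have measure at least $2\delta$. In that case the vertices $x\in P$ with $\deg_a(x,P')\ge\delta$ have measure at least $\delta$. A part is \emph{high} if its level is at least $H/2$.

An edge $xy$ of colour $a$ is \emph{typical} if $x$ and $y$ lie in adjacent parts $P$ and $P'$, with $\deg_a(x,P')\ge\delta$ and $\deg_a(y,P)\ge\delta$. In each colour the other edges have measure at most $3\alpha$. By \eqref{eq:lip}, the levels of the ends of a typical edge, in its colour, differ by at most $60\lambda$. If $x$ lies on a typical edge of colour $a$, we call its part its \emph{position} in colour $a$.

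\begin{lemma}\label{lem:lift}
Let $P_0,\dots,P_j$ be a walk in $G_a$ that visits a high part, where $j\le g$. Suppose that $\deg_a(x,P_0)\ge\delta$ and $\deg_a(y,P_j)\ge\delta$. If $m\in\{n-1,n\}$ has the same parity as $j$, then
\[
W_a^m(x,y)\ge2^{H/2}\tau^{n-1}.
\]
Consequently, if $j$ is odd, then $x\ne y$. In particular, no odd closed walk of length at most $g$ in $G_a$ visits a high part.
\end{lemma}

\begin{proof}
Write $W=W_a$. Let $A,B$ be subsets of a high part $P$, of measure at least $\delta$. By Lemma \ref{lem:parts}, each of $W^2\one_A$ and $W^2\one_B$ is at least $\delta^5$ on all of $P$ except a set of measure less than $\delta$. So both are at least $\delta^5$ on a set $K\subseteq P$ of measure at least $\delta$. For $0\le u\le s$ it follows that
\[
\langle\one_A,W^{2u+4}\one_B\rangle\ge\delta^{10}\|W^u\one_K\|_2^2\ge\delta^{10}\langle W^u\one,\one_K\rangle^2\ge\delta^{12}2^H\tau^{n-1}.
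\]
Take $2u=m-3j-6$. At one index $i$ for which $P_i$ is high, set $m_i=2u+4$ and $\kappa_i=\delta^{12}2^H\tau^{n-1}$. At all other indices set $m_i=2$ and $\kappa_i=\delta^5$. Then $\langle\one_A,W^{m_i}\one_B\rangle\ge\kappa_i$ for all $A,B\subseteq P_i$ of measure at least $\delta$.

By downward induction on $i$, every $w$ with $\deg_a(w,P_i)\ge\delta$ satisfies
\[
W^{1+(m_i+1)+\dots+(m_j+1)}(w,y)\ge\kappa_i\cdots\kappa_j.
\]
In the induction, $A$ is the neighbourhood of $w$ in $P_i$. The set $B$ is the neighbourhood of $y$ in $P_j$ if $i=j$, and otherwise consists of the vertices of $P_i$ with degree at least $\delta$ into $P_{i+1}$. Taking $i=0$ gives $W^m(x,y)\ge\delta^{5g+12}2^H\tau^{n-1}\ge2^{H/2}\tau^{n-1}$.

If $j$ is odd and $x=y$, this contradicts \eqref{eq:opt}. For an odd closed walk, take $x=y$ to be any vertex with degree at least $\delta$ into $P_0$.
\end{proof}

\subsection{Classes}

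\begin{df}
Let $\theta\ge H/2$, $r\le D$ and $\eps\le\beta\le\gamma$. A $(\theta,r,\beta)$-class is a set $X\subseteq V$, together with a set $S=S_X$ of $t=t_X\in\{1,2\}$ colours, such that:
\begin{itemize}
\item $\mu(X)\ge(1-\beta)t\tau$;
\item $h_a<H$ on $X$ for every $a\in S$;
\item for every $b\notin S$, each vertex of $X$ has $h_b\ge\theta$ and has a position in colour $b$, and any two of these positions are joined in $G_b$ by an even walk of length at most $r$.
\end{itemize}
For $b\notin S$, we let $c_b(X)$ be the position in colour $b$ of a fixed vertex of $X$.
\end{df}

Note that $2^t\sigma=t\tau$ for $t\in\{1,2\}$. So a class should be thought of as filling $2^t$ of the $2^k$ available places.

\begin{lemma}\label{lem:sat}
A $(\theta,r,\beta)$-class $X$ satisfies $\mu(X)\le(1+2\eps)t\tau$ and
\begin{equation}\label{eq:sat}
\int_{V\setminus X}\deg_a(y,X)^2\,d\mu(y)=O(\beta\tau^3)\qquad(a\in S).
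\end{equation}
If $X,X'$ are disjoint classes whose third parameters are at most $\beta$, then all but an $O(\sqrt\beta)$ proportion of the edges between them are typical and have colours outside $S_X\cup S_{X'}$.
\end{lemma}

\begin{proof}
Put $m=\mu(X)$. By Lemma \ref{lem:lift}, no typical edge inside $X$ has a colour outside $S$. Thus $\sum_{a\in S}\langle\one_X,W_a\one_X\rangle\ge m^2-3k\alpha$. Each term is at most $(1+\eps)\tau m$ by Lemma \ref{lem:norm}. This gives the bound on $m$, and shows that each term is at least $(1-O(\beta))\tau m$. By Cauchy--Schwarz, $\int_X\deg_a(y,X)^2\,d\mu(y)\ge(1-O(\beta))\tau^2m$. The integral over all of $V$ is at most $(1+\eps)^2\tau^2m$, which proves \eqref{eq:sat}. The last assertion follows from \eqref{eq:sat} and Cauchy--Schwarz, since $3k\alpha$ is much smaller than $\eps\tau^2$.
\end{proof}

Say that a vertex $z$ is \emph{attached} to a class $X$ if $\sum_{b\notin S}\deg_b(z,X)\le\gamma\tau$. Say that $z$ \emph{belongs} to $X$ if, for every $b\notin S$, it has colour-$b$ degree at least $\delta$ into some part that is joined to $c_b(X)$ by an odd walk of length at most $D+1$. Let $\widehat X$ be the set of attached vertices, and let $X^+$ be the set of vertices that belong to $X$. The next lemma is where we gain exactness.

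\begin{lemma}\label{lem:exact}
Every class satisfies $X\subseteq X^+\subseteq\widehat X$ and
\[
\mu(X^+)+\tfrac9{10}\,\mu(\widehat X\setminus X^+)\le t\tau.
\]
If equality holds, then $T=\tau^{n-1}$ and all edges inside $X^+$ have colours in $S$.
\end{lemma}

\begin{proof}
Each vertex of $X$ lies on a typical edge in every colour $b\notin S$, so $X\subseteq X^+$. If $z,z'\in X^+$ and $b\notin S$, then Lemma \ref{lem:lift}, applied to an even walk through $c_b(X)$, gives $W_b^{n-1}(z,z')\ge2^{H/2}\tau^{n-1}$. Therefore
\begin{equation}\label{eq:cost}
W_b^n(z,z)\ge2^{H/2}\tau^{n-1}\deg_b(z,X^+)\qquad(z\in X^+,\ b\notin S).
\end{equation}
By \eqref{eq:opt} we get $\deg_b(z,X^+)\le2^{-H/2}$. In particular $X^+\subseteq\widehat X$.

An attached vertex has degree at least $\tau/3$ into $X$ in some colour of $S$. So \eqref{eq:sat} gives $\mu(\widehat X\setminus X)=O(\gamma\tau)$. Put $m=\mu(\widehat X)=(1+O(\gamma))t\tau$ and $y=\mu(\widehat X\setminus X^+)$. Consider the edges in $\widehat X$ with colours outside $S$. Let $e_1$ be the measure of those inside $X^+$, and let $e_2$ be the measure of the rest. Then
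\[
e_1\le k2^{-H/2},\qquad e_2\le2y\bigl(\gamma\tau+\mu(\widehat X\setminus X)\bigr)=O(\gamma\tau y).
\]
For $a\in S$, let $U_a$ be the restriction of $W_a$ to $\widehat X$. By Lemma \ref{lem:norm},
\[
\|U_a\|\le(1+\eps)\tau+\bigl(2m\,\mu(\widehat X\setminus X)\bigr)^{1/2}\le1.01m/t.
\]
So Lemma \ref{lem:robust} applies, and $F=\sum_{a\in S}\tr U_a^n$ is at least $t(m/t)^n\exp(-20n(e_1+e_2)/m^2)$.

In the other direction, integrate \eqref{eq:opt} over $\widehat X$ and use \eqref{eq:cost}. This gives $mT\ge F+2^{H/2}Te_1$, and hence $F\le mT\exp(-2^{H/2}e_1/m)$. Since $2^{H/2}/m\ge20n/m^2+1$, the two bounds together yield
\[
(m/t)^{n-1}\le T\exp(-e_1+20ne_2/m^2).
\]
Let $\kappa=(T\exp(-e_1))^{1/(n-1)}/\tau\le1$. Then $m\le\kappa t\tau\exp(O(\gamma y/\tau))\le\kappa t\tau+y/10$. This is the required inequality, and equality forces $\kappa=1$.
\end{proof}

For $0\le i\le k+3$, put $H_i=H-i\lambda^9$. A \emph{family of stage $i$} is a collection $\cF$ of disjoint $(H_i,2i,\gamma)$-classes. Its number of \emph{free places} is
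\[
q=2^k-\sum_{X\in\cF}2^{t_X}.
\]
To apply Lemma \ref{lem:pack}, we represent a class $X$ by $2^{t_X}$ \emph{copies}. The copies receive all possible sign patterns in the colours of $S_X$, and have no positions in these colours. In each other colour $b$ they have position $c_b(X)$. By Lemma \ref{lem:sat}, copies of different classes of $\cF$ have positions joined by an odd walk of length at most $4i+1\le\lambda^2$ in some colour. Lemmas \ref{lem:pack} and \ref{lem:lift} now show that $q\ge0$.

Let $Z_0$ be the set of vertices attached to no class of $\cF$. Let $Z_1$ be the set of vertices that are attached to exactly one class and do not belong to it. When Lemma \ref{lem:exact} is summed over $\cF$, the vertices of $Z_1$ are counted with weight $9/10$, and those outside $Z_0\cup Z_1$ with weight at least $1$. Hence
\begin{equation}\label{eq:free}
q\sigma\le\mu(Z_0)+\tfrac1{10}\mu(Z_1).
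\end{equation}

\begin{lemma}\label{lem:finish}
If some family has $q=0$, then $T=\tau^{n-1}$ and the partition in Theorem \ref{thm:weighted} exists.
\end{lemma}

\begin{proof}
Suppose that there is a vertex $z\in Z_0\cup Z_1$. Add $z$ to each $G_a$, and join it to the high parts into which it has colour-$a$ degree at least $\delta$. If $z\in Z_1$ is attached to $X$, choose a colour $b\notin S_X$ in which the condition for belonging fails, and also join $z$ to $c_b(X)$ in $G_b$.

There is no odd closed walk through $z$ of length at most $\lambda^9$. Indeed, such a walk would contain an odd walk $P_0,\dots,P_j$ in the original graph with both ends joined to $z$. If exactly one end uses the extra edge, this contradicts the choice of $b$. Otherwise it contradicts Lemma \ref{lem:lift}.

If $z$ is not attached to a class $X'$, then in some colour outside $S_{X'}$ it has degree at least $\gamma\tau\alpha^2/k\ge\delta$ into a part meeting $X'$. This part is high. So we may apply Lemma \ref{lem:pack}, with $r=\lambda^2$, to the $2^k$ copies and one more element whose position is $z$ in every colour. This is a contradiction.

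Thus $Z_0\cup Z_1$ is empty and equality holds in \eqref{eq:free}. It follows that every vertex belongs to exactly one class and is attached to no other, and that equality holds in Lemma \ref{lem:exact} for each class. So $T=\tau^{n-1}$, and the sets $X^+$ partition $V$, have measure $t_X\tau$, and span only colours in $S_X$. Identical twins belong to the same class, so this is also a partition of the original vertex set. By \eqref{eq:sid}, closed walks inside these sets contribute at least $\sum_Xt_X\tau^n=\tau^{n-1}$ to $T$. There can therefore be no others.
\end{proof}

\subsection{Finding new classes}

Fix a family $\cF$ of stage $i\le k+2$ with $q\ge1$. Call a vertex \emph{ordinary} if the non-typical edges at it lead to a set of measure less than $\gamma\tau$. The other vertices have measure at most $3k\alpha/(\gamma\tau)\le\eps\sigma$. An ordinary vertex $x$ that is not attached to $X\in\cF$ has a typical edge to $X$ in some colour $b\notin S_X$. In every such colour,
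\begin{equation}\label{eq:heavy}
h_b(x)\ge H_i-60\lambda .
\end{equation}

We first find classes in which the connecting walks may be rather long.

\begin{lemma}\label{lem:loose}
We have $\mu(Z_0)\ge\sigma/2$ and $q\sigma\le(1+O(\eps))\mu(Z_0)$. Moreover, there are $\theta\in[H_{i+1},H_i-60\lambda]$ and a collection $\cN$ of disjoint $(\theta,D,\lambda^{-3})$-classes in $Z_0$, covering measure at least $(1-O(\lambda^{-3}))\mu(Z_0)$. Every vertex of a class $X\in\cN$ is ordinary and has $h_a<\theta$ for all $a\in S_X$.
\end{lemma}

\begin{proof}
Let $Z=Z_0\cup Z_1$ and $\zeta=\mu(Z)$. By \eqref{eq:free}, $\zeta\ge\sigma$. Averaging over $\lambda^7$ disjoint intervals, we can choose an integer $\theta$ in the stated range so that the vertices of $Z$ having some level in $[\theta,\theta+60\lambda]$ have measure at most $\eps\zeta$. Discard them, and discard the vertices of $Z$ that are not ordinary. Call a colour $a$ \emph{light} at $x$ if $h_a(x)<\theta$, and \emph{heavy} otherwise. Let $S(x)$ be the set of light colours and let $t(x)=|S(x)|$. The colour of a typical edge between two remaining vertices is light at both ends or heavy at both ends.

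\emph{Random signs.} We put weights on each $G_a$ as follows. Every $x\in Z$ at which $a$ is heavy puts weight $\mu(x)$ on its position, if it has one. Every $x\in Z_1$ also puts weight $\mu(x)$ on $c_a(X)$, where $X$ is the class to which it is attached, provided that $a\notin S_X$. All weighted parts are high, and the total weight is at most $2\zeta$. Apply Lemma \ref{lem:balls} with $r=\lambda^9$ and $\beta=\lambda^{-7}$. The clusters have radius at most $D/2$. Discard each vertex that put weight on a part outside the clusters, in any colour. The set $Z'$ of remaining vertices satisfies $\mu(Z\setminus Z')\le4\eps\zeta$.

Give each cluster an independent uniform sign. The \emph{parity} of a part in a cluster is the parity of its distance from the centre. Such a part receives the sign of its cluster if its parity is even, and the opposite sign otherwise. By Lemma \ref{lem:lift}, if two signed parts are joined by a walk of length $j\le\lambda^9$, then the product of their signs is $(-1)^j$.

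If $a$ is heavy at $x\in Z'$ and $x$ has a position in colour $a$, give $x$ the sign of that position. In all other cases give $x$ an independent uniform sign in colour $a$. The sign vectors divide $Z'$ into \emph{cells}. A class $X\in\cF$, and each of its copies, receives the sign of $c_b(X)$ in colour $b\notin S_X$ whenever that part has a sign.

Call $x\in Z'$ \emph{available} if $x\in Z_0$, or if $x\in Z_1$ and its sign is opposite to that of its class $X$ in some colour outside $S_X$. Each $x\in Z'\cap Z_1$ is available with probability at least $1/2$. Otherwise, in every colour $b\notin S_X$ its position would have the same cluster and parity as $c_b(X)$, and then $x$ would belong to $X$.

At most $q$ cells contain an available vertex. To see this, take one available vertex from each such cell, together with all copies of the classes in $\cF$. The chosen vertices keep their signs in all colours, and their positions in heavy colours only. Conditions (i) and (ii) of Lemma \ref{lem:pack} hold with $r=\lambda^2$. For (iii), two chosen vertices have opposite signs in some colour, and so do a chosen vertex and a class to which it is attached. To any other class, a chosen vertex has a typical edge whose colour is heavy by \eqref{eq:heavy}. This gives an odd walk of length at most $2i+1$ between their positions. The lemma now proves the assertion.

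\emph{A second moment.} Let $w=1$ on $Z'\cap Z_0$, $w=1/2$ on $Z'\cap Z_1$, and $w=0$ elsewhere. Put $u=\int w^2\,d\mu$. Let $A$ be the integral of $w$ over the available vertices, and let $B$ be the sum over cells of the square of the integral of $w$ over the cell. Then $A^2\le qB$, so $B\ge2\sigma A-q\sigma^2$. We have $\E A\ge u\ge\mu(Z_0)+\mu(Z_1)/4-4\eps\zeta$. With \eqref{eq:free}, this gives
\begin{equation}\label{eq:lower}
\E B\ge\sigma\left(u+\tfrac3{20}\mu(Z_1)-4\eps\zeta\right).
\end{equation}

For an upper bound, divide $Z'$ into \emph{types}. A vertex with no position in one of its heavy colours forms a type on its own. Two other vertices have the same type if they have the same light colours and, in each heavy colour, their positions have the same cluster and parity.

The ends of a typical edge of a heavy colour lie in different cells. Non-typical edges and pairs with $x=y$ contribute at most $4k\alpha$ to $B$. Any distinct $x,y$ lie in the same cell with probability at most
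\[
2^{-|S(x)\cup S(y)|}\le2^{-(t(x)+t(y))/2}.
\]
If their types differ, the last bound improves by a factor $2^{-1/2}$: either $S(x)\ne S(y)$, or their signs agree with probability at most $1/2$ in some further colour.

Let $f_a(x)=w(x)2^{-t(x)/2}$ if $a\in S(x)$, and let $f_a(x)=0$ otherwise. Write $\sum_a\langle f_a,W_af_a\rangle=\Sigma_1+\Sigma_2$, where $\Sigma_1$ comes from pairs of the same type and $\Sigma_2$ from the other pairs. We have shown that
\[
\E B\le\Sigma_1+2^{-1/2}\Sigma_2+4k\alpha.
\]
Since $t2^{-t}\le1/2$ for all integers $t\ge0$, Lemma \ref{lem:norm} gives
\[
\Sigma_1+\Sigma_2\le(1+\eps)\tau\int w(x)^2\,t(x)2^{-t(x)}\,d\mu(x)\le(1+\eps)\sigma u.
\]
Compare these bounds with \eqref{eq:lower}, noting that $4k\alpha\le\eps\sigma\zeta$. We find that
\[
\mu(Z_1)=O(\eps\zeta),\qquad\Sigma_2=O(\eps\sigma\zeta),\qquad\Sigma_1\ge(1-O(\eps))\sigma\zeta.
\]
The first of these and \eqref{eq:free} prove the first sentence of the lemma.

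\emph{The classes.} A type $X$ with $t$ light colours contributes to $\Sigma_1$ at most
\begin{equation}\label{eq:type}
2^{-t}\min\{\mu(X)^2,(1+\eps)t\tau\mu(X)\}\le(1+\eps)\sigma\mu(X).
\end{equation}
By Markov's inequality, all of $Z$ except a set of measure $O(\lambda^{-3}\zeta)$ is covered by types $X$ that contribute at least $(1-\lambda^{-3}/2)\sigma\mu(X)$ and satisfy $\mu(X\cap Z_1)\le\lambda^{-3}\mu(X)/2$. For these types, \eqref{eq:type} forces $t\in\{1,2\}$ and $\mu(X)\ge(1-\lambda^{-3}/2)t\tau$. In particular they are not single vertices. So $X\cap Z_0$, with its set of light colours, is a $(\theta,D,\lambda^{-3})$-class. Let $\cN$ consist of these classes.
\end{proof}

We cannot simply add $\cN$ to $\cF$, since the lengths of the connecting walks would then be multiplied by a power of $\lambda$ in each round. A second use of Lemma \ref{lem:pack} shows that most new classes are connected by much shorter walks.

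\begin{lemma}\label{lem:grow}There is a family of stage $i+1$ for which the set of unattached vertices has measure at most $\mu(Z_0)/2$.
\end{lemma}

\begin{proof}
The classes of $\cF\cup\cN$ are disjoint, since each class of $\cF$ consists of vertices attached to it. Say that a colour \emph{separates} two of these classes $X,X'$ if it lies outside $S_X\cup S_{X'}$ and appears on a typical edge between them. By Lemma \ref{lem:sat}, any two classes are separated by some colour. Call $X'$ a \emph{$b$-partner} of $X$ if $b$ is the only such colour.

Let $\cN_b$ consist of the classes $X\in\cN$ with $b\notin S_X$ that have no $b$-partner. For a fixed $b$, take the copies of all classes in $\cF\cup\cN$. Replace each copy of a class in $\cN_b$ by two elements with opposite signs, and no position, in colour $b$. Lemma \ref{lem:pack} still applies, now with $r=2D+1$, because $(2D+1)L(k)\le g$. It gives
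\[
\sum_{X\in\cN}2^{t_X}+\sum_{X\in\cN_b}2^{t_X}\le q.
\]
By Lemma \ref{lem:sat}, $2^{t_X}\sigma\ge\mu(X)/(1+2\eps)$. So Lemma \ref{lem:loose} shows that $\cN_b$ covers measure $O(\lambda^{-3})\mu(Z_0)$. Summing over $b$, we see that all but an $O(\lambda^{-2})$ proportion of $Z_0$ is covered by classes $X\in\cN$ that have a $b$-partner for every $b\notin S_X$.

Consider such an $X$, a colour $b\notin S_X$, and a $b$-partner $X'$.

Suppose first that $X'\in\cF$. Every $x\in X$ is ordinary and not attached to $X'$, so it has a typical edge to $X'$ in a colour outside $S_{X'}$. By \eqref{eq:heavy}, this colour is also outside $S_X$, so it is $b$. Hence any two positions of $X$ in colour $b$ are joined by an even walk of length at most $2i+2$.

Suppose instead that $X'\in\cN$. By Lemma \ref{lem:sat}, all but an $O(\lambda^{-3/2})$ proportion of the edges between $X$ and $X'$ are typical edges of colour $b$. Some $y\in X'$ is therefore joined by such edges to all but an $O(\lambda^{-3/2})$ proportion of $X$. Remove the exceptional vertices from $X$. Any two remaining positions in colour $b$ are joined by a walk of length two.

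Doing this for all $b\notin S_X$ removes an $O(\lambda^{-1/2})$ proportion of $X$, and leaves an $(H_{i+1},2i+2,\gamma)$-class. Add all these classes to $\cF$. They cover at least half of $Z_0$, and their vertices are now attached by Lemma \ref{lem:exact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weighted}]
Start with the empty family of stage $0$, and apply Lemma \ref{lem:grow} as long as $q\ge1$. At stage $i$ we have $\mu(Z_0)\le2^{-i}$. By Lemma \ref{lem:loose}, $\mu(Z_0)\ge2^{-k-1}$ whenever $q\ge1$. So we reach a family with $q=0$ by stage $k+2$, and Lemma \ref{lem:finish} completes the proof.
\end{proof}

\section{Concluding remarks}

Let $n_0(k)$ be the least odd integer from which the formula in Theorem \ref{thm:main} holds for all odd lengths. We have shown that
\[
L(k-1)\le n_0(k)=O(k^{35}).
\]
We have not determined the order of growth of either $L(k)$ or $n_0(k)$. It would be interesting to know whether they have the same order. This would mean that the only essential way to beat the doubling colouring is to find a larger colouring without short monochromatic odd cycles.

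Our methods also say nothing about a fixed cycle as $k$ grows, where the answer is very different. Steiner \cite{St} showed that, for each fixed odd $n$, there are $k$-colourings of complete graphs of order superexponential in $k$ with no monochromatic odd cycle of length at most $n$. Blowing these up shows that $c_k(C_n)$ decays superexponentially in $k$. The rate of decay is unknown to us, even for $n=5$.

Finally, Janzer and Yip \cite{JY} pointed out that their approach is limited by the value of the theta function on complements of odd cycles, and related this limit to Shannon capacity. The proof of Theorem \ref{thm:L} avoids it because it does not use a submultiplicative parameter. It obtains exactly $2^k$, but only while $k$ is small compared with the odd girth. For the same reason it gives no new upper bound on any Shannon capacity.

\end{document}
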